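# Strassen's additivity conjecture fails in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Waring rank is not additive on sums of forms in independent variables, in any degree $d\ge 3$. In fact, every form in $m$ variables can be added to a suitable partner at a cost of $O_d(m)$ powers, although its own rank is typically of order $m^{d-1}$. For tensors of order at least four, we give explicit examples over every field in which a direct sum has asymptotically the rank of a single summand. Finally, we show that border Waring rank is not additive: in every degree $d\ge3$, a sum of arbitrarily many forms can have almost the same border rank as each summand.

## 1. Introduction

The *rank* $R(T)$ of a tensor $T\in V_1\otimes\dots\otimes V_d$ is the least number of decomposable tensors with sum $T$. The *Waring rank* $\operatorname{rk}(F)$ of a form $F\in S^dV$ is the least number of $d$th powers of linear forms with sum $F$. The *border Waring rank* $\operatorname{brk}(F)$ is the least $r$ such that $F$ is a limit of forms of Waring rank at most $r$. Border rank of tensors is defined in the same way.

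We identify forms with symmetric tensors by $\ell^d\mapsto\ell^{\otimes d}$, so $R(F)\le \operatorname{rk}(F)$. The symbol $\oplus$ denotes a sum in independent variables. The field is $\mathbb C$, except in Theorem B.

All these ranks are subadditive. Strassen [13] conjectured that tensor rank is additive under $\oplus$. The symmetric conjecture asserts that $\operatorname{rk}(F\oplus G)=\operatorname{rk}(F)+\operatorname{rk}(G)$; see [1] and [14, Question 1].

### Previous results

**Waring rank.** Additivity holds for monomials [3], for two binary forms or when one summand is a power [1], and for families of $e$-computable forms [2]. Teitler [14] proved it when the summands attain one of several common lower bounds, such as a catalecticant bound.

A preprint of Shitov [12] reports counterexamples over infinite fields of characteristic other than $2$ and $3$. I know this preprint only from its abstract and from Li's accounts [8, 9], and I understand its counterexamples to be cubics. I know of no earlier counterexample in degree $d\ge4$. Li [9] asks how large the failure can be. For order three he bounds it by a quadratic function of the number of variables of the smaller summand.

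**Tensor rank.** Shitov [11] disproved Strassen's conjecture for tensors of order three. His proof requires an infinite field and gives no explicit example. Christandl, Gesmundo, Michałek and Zuiddam [4] explain why order-three examples do not transfer to higher order, and they record the higher-order problem as open.

**Border rank.** Schönhage [10] showed that border rank of order-three tensors can fail to be additive by a factor approaching two. The paper [4] extends this to higher order. For border Waring rank, Teitler [14] gives a sufficient condition for additivity. The general question is recorded as open in October 2026 in [8, §1.2].

### New results

**Theorem A.** *For every $d\ge3$ there is a constant $C_d$ with the following property. For every form $G$ of degree $d$ in $m$ variables, there is a form $F$ of degree $d$ such that*
$$\operatorname{rk}(F\oplus G)\le R(F)+C_d\,m .$$
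*In particular, $\operatorname{rk}(F\oplus G)\le \operatorname{rk}(F)+C_dm$ and $R(F\oplus G)\le R(F)+C_dm$.*

Counting dimensions, a general $G$ satisfies
$$\operatorname{rk}(G)\ge R(G)\ge \frac1{dm}\binom{m+d-1}{d}.$$
This exceeds $C_dm$ for large $m$. Thus **additivity of Waring rank and of tensor rank fails in every degree $d\ge3$**, and the saving can be all but a vanishing fraction of the rank of $G$.

Both questions of [14], on additivity of ranks and on splitting of minimal decompositions, therefore have negative answers in every degree $d\ge 3$. The quadratic bounds of [9] also have the right order of growth. Theorem A is optimal up to the constant: if $G$ depends essentially on $m$ variables, then $\operatorname{rk}(F\oplus G)\ge R(F)+m$ for all $F$, by (2) below.

**Theorem B.** *Let $d\ge4$ and $p=\binom{d-1}{\lfloor d/2\rfloor-1}$, so that $p\geq3$. There is an integer $N=N(d)\ge 1$ with the following property. Over any field, and for every $n\ge1$ such that $n+1$ is nonzero in that field, there are explicit tensors $T_1,\dots,T_p$ of order $d$ with*
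$$R(T_1)=\dots=R(T_p)=n^N,\qquad R(T_1\oplus\dots\oplus T_p)\le (n+1)^N .$$

Always $R(S\oplus T)\ge\frac12(R(S)+R(T))$. Letting $n\to\infty$ shows that this trivial constant $\frac12$ is optimal in every order $d\ge4$, over every field.

**Theorem C.** *For all $d\ge3$, $p\ge2$ and $\varepsilon>0$ there are nonzero forms $Q_1,\dots,Q_p$ of degree $d$ with*
$$\operatorname{brk}(Q_1\oplus\dots\oplus Q_p)\le(1+\varepsilon)\min_j\operatorname{brk}(Q_j).$$
*The same statement holds for border rank of tensors of order $d$.*

Section 2 proves Theorem B, Sections 3–5 prove Theorem A, and Section 6 proves Theorem C. The three proofs are independent.

**Notation.** We write $[q]=\{1,\dots,q\}$ and call the factors $V_k$ *slots*. The tensor $u\otimes_k c$ is obtained by inserting the vector $u$ in slot $k$ of a tensor $c$ of order $d-1$. A *retraction* onto a subspace is a linear map onto it that fixes it pointwise. We use two standard facts: applying linear maps to the slots does not increase rank, and the rank of any matrix flattening of $T$ is at most $R(T)$.

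## 2. Tensors of order at least four

### A small example

Suppose $n+1$ is nonzero in the field. The $(n+1)\times(n+1)$ matrices with zero row and column sums form an algebra. It is isomorphic to the algebra of $n\times n$ matrices, by an isomorphism preserving traces. For such matrices, with subscripts modulo $4$,
$$
\operatorname{tr}(X_1X_3)\operatorname{tr}(X_2X_4)+\operatorname{tr}(Y_1Y_2Y_3Y_4)
=\sum_{i_1,\dots,i_4=1}^{n+1}\ \prod_{k=1}^4\Big(X_k[i_{k+1},i_{k+3}]+Y_k[i_k,i_{k+1}]\Big).\tag{1}
$$

To check this, expand the product. The two pure terms give the left side. In any mixed term there is a $k$ such that factor $k$ contributes $X_k$ and factor $k+1$ contributes $Y_{k+1}$. The index $i_k$ then occurs exactly once, in factor $k+3$, so summing over it gives zero.

Each of the two quadrilinear forms on the left has rank $n^4$. The upper bounds are immediate, and the lower bounds come from the flattenings $12|34$ and $13|24$ respectively. By (1), their direct sum has rank at most $(n+1)^4$. For $n=6$ this gives
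$$2401<1296+1296.$$

The use of zero-sum spaces recalls Schönhage's example [10] and the group constructions of Cohn, Kleinberg, Szegedy and Umans [5]. Here all mixed terms vanish exactly, and different flattenings certify the ranks of different summands.

### Proof of Theorem B

Let $I_1,\dots,I_p$ be the subsets of $[d]$ of size $\lfloor d/2\rfloor$ that contain $1$. For $j\ne j'$, each of $I_j,I_j^c$ meets each of $I_{j'},I_{j'}^c$.

Let $\Omega$ be the set of tuples $\omega=(e_1,\dots,e_p)$ in which $e_j$ is an edge of the complete bipartite graph between $I_j$ and $I_j^c$. Put $N=|\Omega|$. On functions on $[n+1]^\Omega$, consider the multilinear form
$$\Theta(f_1,\dots,f_d)=\sum_{x\in[n+1]^\Omega}f_1(x)\cdots f_d(x).$$
It has rank at most $(n+1)^N$.

Let $V_{j,k}$ consist of the functions that depend only on the coordinates $\omega$ with $k\in e_j(\omega)$, and that sum to zero along each of these coordinates. Let $T_j$ be the restriction of $\Theta$ to $V_{j,1}\times\dots\times V_{j,d}$.

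*The rank of $T_j$.* The zero-sum functions on $[n+1]$ form an $n$-dimensional space. The standard pairing on it is nondegenerate because $n+1\neq0$. Each $V_{j,k}$ is a tensor product of copies of this space, and $T_j$ is the product, over $\omega\in\Omega$, of the pairings between the two ends of $e_j(\omega)$. Expanding gives $R(T_j)\le n^N$. The flattening $I_j|I_j^c$ is a Kronecker product of $N$ invertible $n\times n$ matrices, so equality holds.

*The rank of the sum.* Pull back $\Theta$ along the addition maps from the external direct sums $\bigoplus_jV_{j,k}$. We claim that the result is $\bigoplus_jT_j$. We must show that $\Theta$ vanishes on $\prod_kV_{\sigma(k),k}$ for every nonconstant $\sigma:[d]\to[p]$.

Put $S_j=\sigma^{-1}(j)$. These sets are disjoint, so there is at most one $j$ for which $S_j$ contains $I_j$ or $I_j^c$. Let $j_0$ be that index if it exists, and otherwise any index with $S_{j_0}\ne\emptyset$.

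The set $S_{j_0}$ is nonempty and proper, and a complete bipartite graph is connected. So we can choose $e_{j_0}$ with exactly one end in $S_{j_0}$. For $j\neq j_0$, choose $e_j$ with one end in $I_j\setminus S_j$ and the other in $I_j^c\setminus S_j$.

The coordinate $\omega=(e_1,\dots,e_p)$ is used by exactly $\sum_j|e_j\cap S_j|=1$ of the spaces $V_{\sigma(k),k}$. Summing over this coordinate gives zero. ∎

## 3. Removing the nonlinear mixed terms

The plan for Theorem A is as follows. To obtain $G=\sum v_i^d$ at no extra cost, we replace powers $z_i^d$ in the partner by $(z_i+v_i)^d$. This creates mixed terms. We cancel them using more powers, chosen so that the tensor rank of the partner grows by almost exactly the number of powers spent. This section treats the mixed terms of degree at least two in $v_i$.

We start with the standard substitution method.

**Lemma 3.1.** *Let $V_k=V'\oplus Z$, where $Z$ has basis $z_1,\dots,z_D$. Suppose*
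$$T=T'+\sum_{s=1}^D z_s\otimes_kc_s,$$
*where slot $k$ of $T'$ lies in $V'$ and the $c_s$ are linearly independent. Then some retraction $V_k\to V'$, applied in slot $k$, lowers the rank of $T$ by at least $D$.*

*Proof.* Take a minimal decomposition of $T$. The $Z$-components of its $k$th factors span $Z$, because the $c_s$ are independent. Choose $D$ of these factors whose $Z$-components form a basis. They span a complement of $V'$, and the retraction along this complement kills $D$ terms. ∎

For example, suppose $G$ depends essentially on $m$ variables and $H$ is any tensor. Substitute for the variables of $G$ in slot $1$ of $H\oplus G$, then send them to zero in slot $2$. This gives
$$R(H\oplus G)\ge R(H)+m.\tag{2}$$

For $1\le e\le d-2$, define the binary form
$$g_e(x,z)=\frac{1}{(e+1)\binom de}\sum_{\zeta^{e+1}=1}\zeta\,(z+\zeta x)^d .$$
It has Waring rank at most $e+1$. Only the powers $x^i$ with $i\equiv e \pmod{e+1}$ survive, so
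$$g_e(x,z)=x^ez^{d-e}+(\text{terms of lower degree in }z).\tag{3}$$

**Lemma 3.2.** *Let $T\in V_1\otimes\dots\otimes V_d$, and let $\ell_k\in V_k$ be nonzero. Adjoin a new basis vector $z$ to every slot. Let $g$ be a nonzero multiple of the tensor obtained from $g_e(x,z)$ by replacing $x$ with $\ell_k$ in slot $k$, for every $k$. Let $s$ be a slot and $\pi$ a linear map on $V_s$ with $\pi(\ell_s)=0$. Then*
$$R(T+g)\ge e+1+R(\pi T),$$
*where $\pi$ acts in slot $s$.*

*Proof.* Since $e+1\le d-1$, we can choose distinct slots $k_1,\dots,k_{e+1}$ different from $s$. We apply Lemma 3.1 to $z$ in these slots in turn. These substitutions leave $T$ unchanged.

At step $i$ we must check that the coefficient of $z$ in slot $k_i$ is nonzero. Choose a set $J$ of $e$ slots that contains $k_1,\dots,k_{i-1}$ but not $k_i$. Extract the coefficient of $z$ in all $d-e$ slots outside $J$. The tensor $T$ contributes nothing. By (3), $g$ contributes a nonzero multiple of $\bigotimes_{k\in J}\ell_k$, and the earlier substitutions fix this tensor. So each step lowers the rank by at least one.

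Finally, apply $\pi$ in slot $s$, extended by $z\mapsto0$. This kills what remains of $g$, because its slot $s$ lies in the span of $\ell_s$ and $z$. ∎

Put $\lambda_s=(-1)^{s-1}\binom{e+1}{s}$. Then $\sum_{s=1}^{e+1}\lambda_sf(s)=f(0)$ for every polynomial $f$ of degree at most $e$. Define
$$\gamma_e(x;w,z_1,\dots,z_{e+1})=\sum_{s=1}^{e+1}\lambda_s\,g_e(x+sw,z_s).$$
This is a sum of $(e+1)^2$ powers. By (3),
$$\gamma_e(x;w,z_1+v,\dots,z_{e+1}+v)=x^ev^{d-e}+(\text{terms of lower degree in }v).\tag{4}$$

**Lemma 3.3.** *Let $H\in U^{\otimes d}$ and $0\ne x\in U$, and let $w,z_1,\dots,z_{e+1}$ be new variables. Then*
$$R\big(H+\gamma_e(x;w,z_1,\dots,z_{e+1})\big)=R(H)+(e+1)^2 .$$

*Proof.* The upper bound is clear. For the lower bound, remove the summands of $\gamma_e$ in the order $s=1,\dots,e+1$, using Lemma 3.2. At stage $s$, take $z=z_s$. Use in slot $s$ the map that sends $w$ to $-x/s$ and fixes $U$ and the remaining $z$'s.

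After the earlier stages, the vectors of the $s$th summand are
$$\ell_k=(1-s/k)x\quad(k<s),\qquad \ell_k=x+sw\quad(k\ge s).$$
They are all nonzero, and the chosen map kills $\ell_s$. So Lemma 3.2 applies, and each stage lowers the rank by at least $e+1$. All the maps fix $H$, and only $H$ remains at the end. ∎

**Proposition 3.4.** *For every $d\ge3$ there are an integer $t$, a space $U_0$, and forms $A\in S^dU_0$ and $B\in S^{d-1}U_0$ such that:*

1. *$\operatorname{rk}(A+vB+v^d)\le t$, where $v$ is a new variable;*
2. *$R(H\oplus A)=R(H)+t$ for every form $H$ of degree $d$.*

*Proof.* We maintain a form $P$ that is a sum of $t$ powers, and whose $v$-free part $A$ satisfies property 2. Start with $P=(z+v)^d$ and $t=1$. Property 2 holds by inequality (2).

For $e=1,\dots,d-2$ in turn, write the coefficient of $v^{d-e}$ in $P$ as $-\sum_ix_i^e$. Here the $x_i$ are nonzero linear forms in the current variables other than $v$. For each $i$, add to $P$ a copy of the left side of (4), with $x=x_i$ and with its own new variables $w,z_1,\dots,z_{e+1}$.

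This cancels the coefficient of $v^{d-e}$ and does not change the higher coefficients. Each copy uses $(e+1)^2$ powers and adds $\gamma_e(x_i;w,z_1,\dots,z_{e+1})$ to $A$. By Lemma 3.3, property 2 persists when $t$ is increased by $(e+1)^2$.

At the end, $P$ has the form $A+vB+v^d$. ∎

## 4. Removing the linear mixed terms

This section uses Shitov's ideas of adjoining slices and of cloning variables to replace arbitrary slices by decomposable ones [11, 12]. We need a version that works in every order and produces a symmetric tensor, and we give a complete proof.

For $T\in V_1\otimes\dots\otimes V_d$ and subspaces $\mathcal E_k\subseteq\bigotimes_{l\ne k}V_l$, put
$$R(T\mid\mathcal E_1,\dots,\mathcal E_d)=\min\Big\{R\Big(T+\sum_k\Delta_k\Big):\ \Delta_k\in V_k\otimes_k\mathcal E_k\Big\}.$$

**Lemma 4.1.** *Let $e=d-1$, let $\mathcal E\subseteq V_1\otimes\dots\otimes V_e$ be a subspace, and let $K\ge 0$. There are spaces $\widehat V_k\supseteq V_k$ for $k\le e$, and a subspace $\mathcal C\subseteq\widehat V_1\otimes\dots\otimes\widehat V_e$, such that:*

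1. *$\mathcal C$ contains $\mathcal E$ and is spanned by decomposable tensors;*
2. *for every $\Delta\in\mathcal C\otimes V_d$ with $R(\Delta)\le K$, there are retractions $\widehat V_k\to V_k$, $k\le e$, that carry $\Delta$ into $\mathcal E\otimes V_d$.*

*Proof.* We may assume $\mathcal E\neq0$. Write the members of a basis of $\mathcal E$ as
$$E_a=\sum_{i\in I_a}x_{i,1}\otimes\dots\otimes x_{i,e},$$
where the index sets $I_a$ partition $[N]$. Fix an integer $q>KN^e$.

Let $M$ be the set of maps $f:[N]\to[e]$, and put $M_{i,k}=\{f:f(i)=k\}$. For each $i$, the sets $M_{i,1},\dots,M_{i,e}$ partition $M$. For $i\neq j$, every $M_{i,k}$ meets every $M_{j,l}$.

Form $\widehat V_k$ by adjoining to $V_k$ new basis vectors $y_{i,k,\alpha}$, for $i\in[N]$ and $\alpha\in[q]^{M_{i,k}}$. For $\sigma\in[q]^M$, write $y_{i,k}(\sigma)$ for the vector with $\alpha=\sigma|_{M_{i,k}}$. Put $\bar y_{i,k}=\sum_\alpha y_{i,k,\alpha}$. Let $\mathcal C$ be spanned by the following tensors:

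- **(a)** $\sum_{i\in I_a}\bigotimes_ky_{i,k}(\sigma)$, for all $a$ and $\sigma$;
- **(b)** $\bigotimes_ky_{i_k,k}(\sigma)$, for all $\sigma$ and all nonconstant $\mathbf i=(i_1,\dots,i_e)\in[N]^e$;
- **(c)** $x_{i,1}\otimes\dots\otimes x_{i,k-1}\otimes(x_{i,k}-\bar y_{i,k})\otimes\bar y_{i,k+1}\otimes\dots\otimes\bar y_{i,e}$, for all $i$ and $k$.

*Property 1.* Types (b) and (c) are decomposable. Modulo type (b), a tensor of type (a) equals the decomposable tensor $\bigotimes_k\sum_{i\in I_a}y_{i,k}(\sigma)$. So $\mathcal C$ is spanned by decomposable tensors.

Summing type (a) over $\sigma$ gives $\sum_{i\in I_a}\bigotimes_k\bar y_{i,k}$, by the partition property. Summing type (c) over $k$ gives $\bigotimes_kx_{i,k}-\bigotimes_k\bar y_{i,k}$. Hence $E_a\in\mathcal C$.

*Property 2.* For $\sigma\in[q]^M$, let $\pi_k^\sigma$ be the retraction that sends each $y_{i,k}(\sigma)$ to $x_{i,k}$ and all other new basis vectors to zero. It sends $\bar y_{i,k}$ to $x_{i,k}$, so $\pi^\sigma=\bigotimes_k\pi_k^\sigma$ kills type (c). It sends the tensor of type (a) with indices $a,\sigma'$ to $E_a$ if $\sigma'=\sigma$, and to zero otherwise. It remains to choose $\sigma$ so that the type (b) part of $\Delta$ is killed.

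For nonconstant $\mathbf i$, let $\Phi_{\mathbf i}(\alpha_1,\dots,\alpha_e)\in V_d$ be the coefficient of $\bigotimes_ky_{i_k,k,\alpha_k}$ in $\Delta$. Only type (b) contributes to this coefficient. It is therefore zero unless the $\alpha_k$ are restrictions of a common $\sigma$; in that case we denote it by $\Phi_{\mathbf i}(\sigma)$. The image under $\pi^\sigma$ of the type (b) part is
$$\sum_{\mathbf i\text{ nonconstant}}x_{i_1,1}\otimes\dots\otimes x_{i_e,e}\otimes\Phi_{\mathbf i}(\sigma).$$

Fix $\mathbf i$. Choose $k,l$ with $i_k\ne i_l$, and choose $f\in M_{i_k,k}\cap M_{i_l,l}$. Fix all coordinates of $\sigma$ except the one indexed by $f$, and let $\sigma_b$ be the point where that coordinate is $b\in[q]$.

Let $\Psi(b,c)$ be the value of $\Phi_{\mathbf i}$ obtained by using $\sigma_b$ in slot $k$ and $\sigma_c$ in the other slots. If $b\ne c$, then slots $k$ and $l$ disagree at $f$, so $\Psi(b,c)=0$. Consequently the slices of $\Delta$ in slot $k$ indexed by those $b$ with $\Psi(b,b)\ne0$ are linearly independent. There are at most $R(\Delta)\le K$ such values of $b$.

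Thus $\Phi_{\mathbf i}(\sigma)\ne0$ for at most a fraction $K/q$ of all $\sigma$. Since $N^eK/q<1$, some $\sigma$ makes every $\Phi_{\mathbf i}(\sigma)$ vanish. ∎

**Lemma 4.2.** *Given $T$ and $\mathcal E_1,\dots,\mathcal E_d$, there are spaces $\widehat V_k\supseteq V_k$ and subspaces $\mathcal E_k\subseteq\mathcal C_k\subseteq\bigotimes_{l\ne k}\widehat V_l$, with each $\mathcal C_k$ spanned by decomposable tensors, such that*
$$R(T\mid\mathcal C_1,\dots,\mathcal C_d)=R(T\mid\mathcal E_1,\dots,\mathcal E_d).$$

*Proof.* We replace the subspaces one at a time, leaving the others unchanged. By symmetry it suffices to describe the replacement of $\mathcal E_d$.

For $k<d$, let $K_k$ be the sum of the ranks of the members of a basis of $\mathcal E_k$. Every tensor in $\widehat V_k\otimes_k\mathcal E_k$ has rank at most $K_k$, whatever $\widehat V_k$ may be. Apply Lemma 4.1 to $\mathcal E_d$ with
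$$K=2R(T)+K_1+\dots+K_{d-1},$$
and call the resulting subspace $\mathcal C_d$.

Let $T+\sum_k\Delta_k$ attain the new minimum. Its rank is at most $R(T)$, so $R(\Delta_d)\le K$. The retractions of Lemma 4.1 carry $\Delta_d$ into $\mathcal E_d\otimes V_d$. They fix $T$, and for $k<d$ they carry $\Delta_k$ into $V_k\otimes_k\mathcal E_k$. So the new minimum is at least the old one. The reverse inequality is clear. ∎

**Proposition 4.3.** *Let $H\in S^dU$ and let $\mathcal E\subseteq S^{d-1}U$ be a subspace. There are a space $\widehat U\supseteq U$ and linear forms $\ell_1,\dots,\ell_D\in\widehat U$ such that $\mathcal E$ lies in the span of the $\ell_s^{d-1}$ and, for new variables $z_1,\dots,z_D$,*
$$R\Big(H+\sum_{s=1}^Dz_s\ell_s^{d-1}\Big)\ge dD+R(H\mid\mathcal E,\dots,\mathcal E).$$

*Proof.* Apply Lemma 4.2 to $H$, with all $V_k=U$ and all $\mathcal E_k=\mathcal E$. Put $\widehat U=\widehat V_1\oplus\dots\oplus\widehat V_d$, and embed $U$ diagonally. Let $p_k:\widehat U\to\widehat V_k$ be the projections, and put $p_{(k)}=\bigotimes_{l\ne k}p_l$. Define
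$$\mathcal C=\{c\in S^{d-1}\widehat U:\ p_{(k)}(c)\in\mathcal C_k\text{ for all }k\}.$$
Each $p_k$ restricts on $U$ to the inclusion $U\subseteq\widehat V_k$, so $\mathcal E\subseteq\mathcal C$.

We claim that $\mathcal C$ is spanned by powers. Grade $S^{d-1}\widehat U$ by the degrees in the $d$ summands. The map $p_{(k)}$ is an isomorphism on the component that has degree one in every summand except the $k$th, and it kills all other components. The common kernel of the $p_{(k)}$ is therefore spanned by forms that omit at least two summands. This kernel is spanned by powers.

Moreover, if $\bigotimes_{l\ne k}a_l\in\mathcal C_k$, then $(\sum_{l\ne k}a_l)^{d-1}$ maps to this tensor under $p_{(k)}$, and to zero under every other $p_{(j)}$. These powers and the common kernel span $\mathcal C$, which proves the claim.

Choose a basis $\ell_1^{d-1},\dots,\ell_D^{d-1}$ of $\mathcal C$. As a tensor,
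$$H+\sum_sz_s\ell_s^{d-1}=H+\frac1d\sum_{k=1}^d\sum_{s=1}^Dz_s\otimes_k\ell_s^{\otimes(d-1)} .$$
Apply Lemma 3.1 to $z_1,\dots,z_D$ in each slot in turn. The coefficients of the $z_s$ in slot $k$ are independent, and substitutions in other slots do not affect them. The rank drops by at least $dD$, leaving a tensor $H+\sum_k\Delta_k$ with $\Delta_k\in\widehat U\otimes_k\mathcal C$.

Applying $p_1\otimes\dots\otimes p_d$ shows that this tensor has rank at least $R(H\mid\mathcal C_1,\dots,\mathcal C_d)=R(H\mid\mathcal E,\dots,\mathcal E)$. ∎

## 5. Proof of Theorem A

Let $V$ be the span of the variables $y_1,\dots,y_m$ of $G$. Write
$$G=\sum_{i=1}^\rho v_i^d,\qquad v_i=\sum_{a=1}^mc_{ia}y_a .$$
Take $t,A,B$ from Proposition 3.4. Let $(A_i,B_i)$ be copies of $(A,B)$ on independent spaces $U_1,\dots,U_\rho$. Put
$$U=\bigoplus_iU_i,\qquad H=\sum_iA_i,\qquad E_a=\sum_ic_{ia}B_i,\qquad\mathcal E=\operatorname{span}(E_1,\dots,E_m).$$
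Apply Proposition 4.3 to $H$ and $\mathcal E$, and define
$$F=H+\sum_{s=1}^Dz_s\ell_s^{d-1}.$$
The variables of $F$ are independent of those of $G$.

**Upper bound for the sum.** Each $E_a$ lies in the span of the $\ell_s^{d-1}$. So there are $b_s\in V$ with
$$\sum_iv_iB_i=\sum_ay_aE_a=\sum_sb_s\ell_s^{d-1}.$$
Therefore
$$F+G=\sum_{i=1}^\rho\big(A_i+v_iB_i+v_i^d\big)+\sum_{s=1}^D(z_s-b_s)\,\ell_s^{d-1}.$$
Each term of the first sum has Waring rank at most $t$. Each term of the second has Waring rank at most $d$, because $\sum_{\zeta^d=1}\zeta^{-1}(\ell+\zeta z)^d=d^2z\ell^{d-1}$. Hence
$$\operatorname{rk}(F\oplus G)\le\rho t+dD.\tag{5}$$

**Lower bound for $F$.** Consider any tensor
$$H'=H+\sum_{k=1}^d\sum_{a=1}^mu_{k,a}\otimes_kE_a,\qquad u_{k,a}\in U .$$
The span $L$ of the $u_{k,a}$ has dimension at most $dm$. Take a basis of $U$ made of bases of the $U_i$, and choose $\dim L$ coordinate functions that are independent on $L$. Let $J\subseteq[\rho]$ index the copies to which these coordinates belong. Then $|J|\le dm$, and $L$ meets $U'=\bigoplus_{i\notin J}U_i$ only in zero.

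So there is a retraction $\pi:U\to U'$ that kills $L$. Applied in all slots, it sends $H'$ to
$$\sum_{i\notin J}A_i+\sum_{i\in J}\pi^{\otimes d}(A_i).$$
By Proposition 3.4, the first sum has rank exactly $(\rho-|J|)t$, and the second has rank at most $|J|t$. Thus $R(H')\ge\rho t-2dmt$. Proposition 4.3 now gives
$$R(F)\ge dD+\rho t-2dmt.\tag{6}$$

Together, (5) and (6) prove the theorem with $C_d=2dt$. ∎

## 6. Border rank

We add the summands one at a time. The next lemma is a symmetric relative of Schönhage's construction [10] and of the Coppersmith–Winograd speedup [6]; see also [7]. We say that $P$ *degenerates* to $Q$ if $Q$ lies in the closure of the orbit of $P$ under linear changes of variables. This relation is transitive, and it implies $\operatorname{brk}(Q)\le\operatorname{rk}(P)$.

**Lemma 6.1.** *Let $U,W,Y$ be independent spaces, with $\dim U=n$, $\dim W=a$ and $\dim(U\oplus W\oplus Y)=n'$. Let*
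$$P=\sum_{s=1}^{r'}u_s^d,\qquad Q=\sum_{s=1}^rw_sy_s^{d-1},$$
*where $r\le r'$, $u_s\in U$, $w_s\in W$ and $y_s\in Y$. Zero vectors are allowed. Then $P\oplus Q$ is a degeneration of a form $P'$ on $U\oplus W\oplus Y$ with*
$$\operatorname{rk}(P')\le r'+2^{d-1}a(a+n)(n')^{d-3}.$$

*Proof.* Start with
$$\sum_{s\le r}(u_s+w_s/d+y_s)^d+\sum_{s>r}u_s^d .$$
Obtain $P'$ by deleting all monomials in the ideal generated by $W\cdot(W\oplus U)$. Each deleted monomial is a variable times one of at most $a(a+n)(n')^{d-3}$ monomials of degree $d-1$. So the deleted part is a sum of at most that many products of $d$ linear forms. Each product has Waring rank at most $2^{d-1}$, by the polarization identity. This proves the rank bound.

The terms of $P'$ that involve $W$ sum to $Q$. The terms involving only $U$ sum to $P$. Every other term involves $Y$ but not $W$. Scale $Y$ by $\tau$ and $W$ by $\tau^{-(d-1)}$, and let $\tau\to0$. ∎

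**Lemma 6.2.** *Let $\dim W=a\le b$ and $\dim Y=(L+1)b$, and suppose that $ab^{d-2}\ge(d-2)!\,r$. Then some form $Q=\sum_{s=1}^rw_sy_s^{d-1}$ has $\operatorname{brk}(Q)\ge rL/(L+2)$.*

*Proof.* Write $Y=X\oplus Z$, with $\dim X=b$ and $\dim Z=Lb$. The space $W\otimes S^{d-2}X$ has dimension at least $r$. So we can choose $w_s\in W$ and $x_s\in X$ such that the $r$ forms $w_sx_s^{d-2}$ are independent. For $z=(z_s)\in Z^r$, put
$$Q_z=\sum_sw_s(x_s+z_s)^{d-1}.$$
The part of $Q_z$ that is linear in $Z$ is $(d-1)\sum_sw_sx_s^{d-2}z_s$, and it determines $z$. The family of forms $Q_z$ therefore has dimension $rLb$.

On the other hand, the forms on $W\oplus Y$ of border rank at most $\beta$ form a variety of dimension at most $\beta(L+2)b$. So some $Q_z$ has border rank at least $rL/(L+2)$. ∎

### Proof of Theorem C for forms

Fix integers $L\ge1$ and $M\ge\max\{2,(d-2)!\}$. For $1\le j\le p$, put
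$$h=M^{p(d-2)},\qquad r=h^{d-1},\qquad b_j=M^jh,\qquad a_j=\frac{(d-2)!\,h}{M^{j(d-2)}} .$$
These are positive integers, and they satisfy
$$a_jb_j^{d-2}=(d-2)!\,r,\qquad a_j\le h\le b_j/M.$$
Lemma 6.2, with $a=a_j$ and $b=b_j$, gives forms $Q_j$ in independent variables with $\operatorname{brk}(Q_j)\ge rL/(L+2)$.

Let $n_j$ be the total number of variables assigned to $Q_1,\dots,Q_j$, with $n_0=0$. Summing a geometric series gives
$$n_j\le2(L+2)b_j,\qquad a_j+n_{j-1}\le(2L+5)\,b_j/M.$$
Hence
$$2^{d-1}a_j(a_j+n_{j-1})\,n_j^{d-3}\le \frac{cr}{M},\qquad c=2^{d-1}(d-2)!\,(2L+5)^{d-2}.\tag{7}$$

Start with $P_0=0$, written as a sum of $r$ zero powers. Apply Lemma 6.1 to $P_{j-1}$ and $Q_j$ to obtain $P_j$, padding decompositions with zero terms when necessary. By (7), $P_j$ has Waring rank at most $r(1+jc/M)$. By induction it degenerates to $Q_1\oplus\dots\oplus Q_j$. Therefore
$$\operatorname{brk}(Q_1\oplus\dots\oplus Q_p)\le\Big(1+\frac{pc}M\Big)\Big(1+\frac2L\Big)\min_j\operatorname{brk}(Q_j).$$
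Choose first $L$ and then $M$ sufficiently large. ∎

### Proof of Theorem C for tensors

Use the same parameters. Take $Q_j$ of format $a_j\times b_j\times\dots\times b_j\times Lb_j$ and of the form $\sum_{s=1}^r c_s\otimes z_s$. Here the $c_s$ are fixed, linearly independent, decomposable tensors in the first $d-1$ slots. Varying the $z_s$ gives a family of dimension $rLb_j$. Tensors of this format with border rank at most $\beta$ form a variety of dimension at most $\beta(L+d-1)b_j$. So we can choose $Q_j$ with border rank at least $rL/(L+d-1)$.

To form $P_j$, add the factors of the $s$th term of $Q_j$ to the corresponding factors of the $s$th term of $P_{j-1}$, for each $s\le r$. Then delete every block that uses the new space in slot $1$ and an old space in some other slot. There are fewer than $2^{d-1}$ such blocks. Each has rank at most $a_jn_{j-1}n_j^{d-3}$, since rank is bounded by the product of the dimensions of any $d-1$ slots. By (7), the deletion costs at most $cr/M$ terms.

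Scale the new space in slot $1$ by $\tau^{-(d-1)}$ and the other new spaces by $\tau$. As $\tau\to0$, the tensor $P_j$ degenerates to $P_{j-1}\oplus Q_j$. So $Q_1\oplus\dots\oplus Q_p$ has border rank at most $r(1+pc/M)$, and we conclude as before. ∎

## 7. What remains open

The partner $F$ in Theorem A has much larger rank than $G$. The theorem therefore does not decide whether $\operatorname{rk}(F\oplus G)/(\operatorname{rk}(F)+\operatorname{rk}(G))$ can approach $\frac12$. The same question for tensor rank in order three is not decided here. Neither is additivity of the cactus rank of forms, which is also considered in [14].

## References

1. E. Carlini, M. V. Catalisano, L. Chiantini, *Progress on the symmetric Strassen conjecture*, J. Pure Appl. Algebra 219 (2015).
2. E. Carlini, M. V. Catalisano, L. Chiantini, A. V. Geramita, Y. Woo, *Symmetric tensors: rank, Strassen's conjecture and e-computability*, arXiv:1506.03176.
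3. E. Carlini, M. V. Catalisano, A. V. Geramita, *The solution to the Waring problem for monomials and the sum of coprime monomials*, J. Algebra 370 (2012), 5–14.
4. M. Christandl, F. Gesmundo, M. Michałek, J. Zuiddam, *Border rank non-additivity for higher order tensors*, arXiv:2007.05458.
5. H. Cohn, R. Kleinberg, B. Szegedy, C. Umans, *Group-theoretic algorithms for matrix multiplication*, FOCS 2005.
6. D. Coppersmith, S. Winograd, *On the asymptotic complexity of matrix multiplication*, SIAM J. Comput. 11 (1982).
7. *Asymptotic rank speedup theorems, revisited*, arXiv:2605.21738.
8. J. Li, *Rank and border rank additivity of complex tensors with a Hankel summand*, arXiv:2610.24982.
9. J. Li, *Upper bounds on the Strassen CP rank gap and symmetric rank gap of third-order tensors*, arXiv:2611.04502.
10. A. Schönhage, *Partial and total matrix multiplication*, SIAM J. Comput. 10 (1981).
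11. Y. Shitov, *Counterexamples to Strassen's direct sum conjecture*, Acta Math. 222 (2019), 363–379.
12. Y. Shitov, *Higher rank substitutions for tensor decompositions. I. Direct sum conjectures*, preprint, 2023.
13. V. Strassen, *Vermeidung von Divisionen*, J. Reine Angew. Math. 264 (1973).
14. Z. Teitler, *Sufficient conditions for Strassen's additivity conjecture*, arXiv:1604.07691.
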